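\documentclass{amsart}
\usepackage{amssymb}

\newtheoremstyle{thm}{}{}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{}{}{}{}{\bfseries}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{dfn}
\newtheorem{dfn}[subsubsection]{Definition}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\der}{\mathrm{der}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2)\textbf{:}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
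\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Langlands correspondence for isocrystals by counting]
{Langlands correspondence for isocrystals\\ by counting representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We give a short proof of T.~Abe's Langlands correspondence for
 overconvergent $F$-isocrystals on curves, and hence of the existence of
 crystalline companions on curves. Like the original proof, it starts from
 L.~Lafforgue's $\ell$-adic theorem and from the $p$-adic form of Deligne's
 recurrence principle. The $p$-adic cohomology of stacks and the $p$-adic
 study of shtukas are replaced by a count of the representations of two
 isomorphic semisimple groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
In \cite[1.2.10]{De2}, P.~Deligne predicted that an irreducible lisse
$\ell$-adic sheaf with determinant of finite order, on a normal variety over
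a finite field of characteristic $p$, belongs to a compatible system, and
that this system has a crystalline member. R.~Crew \cite[4.13]{Cr2} proposed
that this member should be an overconvergent $F$-isocrystal. For curves, the
$\ell$-adic assertions were settled by V.~Drinfeld and L.~Lafforgue
\cite{Laf}. The crystalline one was settled by T.~Abe, who proved the
following; the precise statement is Theorem \ref{main}.

\begin{thm*}[\cite{A2}]
 Let $F$ be the function field of a curve over a finite field. Irreducible
 overconvergent $F$-isocrystals of rank $r$ with determinant of finite order
 on dense open subsets of the curve correspond bijectively to cuspidal
 automorphic representations of $\GL_r(\mb{A}_F)$ with central character of
 finite order. The correspondence preserves unramified places, and the local
 $L$-factors and $\varepsilon$-factors of pairs.
\end{thm*}

The purpose of this paper is to give a simpler proof of this theorem.

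Let us recall how it was first obtained. From the product formula of Abe and
A.~Marmora \cite{AM} and the converse theorem, Abe derived in \cite{A1} a
recurrence principle: once the theorem is known in ranks $<r$, isocrystals of
rank $r$ are automorphic. This principle produces no isocrystal. It reduces
the theorem to the existence of crystalline companions, which is the problem
solved in \cite{A2}. The solution there is to construct six functors for
arithmetic $\mc{D}$-modules on a class of algebraic stacks, then trace maps
and cycle classes, then an $\ell$-independence theorem for correspondences,
and finally to redo $p$-adically Lafforgue's analysis of the boundary of the
moduli of shtukas and of the Hecke action. To our knowledge this is the only
proof in the literature. The results in higher dimension \cite{AE,Ke4,Ke5}
take the theorem as an input, and the $p$-adic adaptation of V.~Lafforgue's
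method begun in \cite{KX} uses the six functors of \cite{A2}.
\medskip

Our argument runs as follows. By induction and the recurrence principle,
every isocrystal of rank $\leq r$ has an $\ell$-adic companion, and we must
show that every irreducible $\ell$-adic sheaf $\sigma$ of rank $r$ arises in
this way. Lafforgue's construction places $\sigma$, up to a twist, in the
cohomology $V$ of a smooth projective family. The crystalline cohomology
$\mc{E}$ of this family is a companion of $V$. The difficulty is to find a
constituent of $\mc{E}$ that matches $\sigma$: the constituents might all
have rank $>r$, and the recurrence principle would then say nothing about
them.

Suppose for a moment that the monodromy groups $G$ of $V$ and $H$ of $\mc{E}$
are connected and semisimple, and that $G$ is simply connected. The poles of
$L$-functions show that $G$ and $H$ have equally many invariants in each
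tensor construction. An elementary argument with root systems then gives
$G\cong H$. So the two groups have the same \emph{finite} number of
irreducible representations of dimension $\leq r$. Taking $\ell$-adic
companions injects those of $H$ into those of $G$. This injection is
therefore a bijection, and $\sigma$ is in its image. In general the argument
works after a finite extension of $F$, and Brauer's induction theorem brings
us back to $F$.

The two deep results that we quote, Lafforgue's theorem \ref{laf} and the
recurrence principle \ref{rec}, are also quoted in \cite{A2}. Beyond them,
the $p$-adic input consists of standard facts about isocrystals on curves and
about the crystalline cohomology of a smooth projective family over a curve.
No result proved in \cite{A2} is used, and arithmetic $\mc{D}$-modules appear
nowhere in our arguments, although the proof of the product formula needs
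them. We do not recover the six functor formalism of \cite{A2}, which has
many other uses.
\medskip

Several of the ideas come from elsewhere. The recovery of a group from the
dimensions of its invariants is due to M.~Larsen and R.~Pink \cite{LP}. Lemma
\ref{torus} is the first step of their method, and Proposition \ref{iso} is a
short substitute, for simply connected groups, for the rest of the proof of
their Theorem~1. Lemma \ref{orth} is the argument of N.~Tsuzuki recorded in
\cite[A.4]{A2}. Monodromy groups of companions were compared in
\cite{Ch,DA,Dr} as an \emph{application} of the Langlands correspondence, and
the method of Larsen and Pink is used for this in \cite{DA}; here we reverse
the implication. H.~Esnault and M.~Groechenig obtain crystalline companions
of rigid objects by a counting argument \cite[\S7]{EG}, with other finite
sets and with \cite{A2} as an input. The use of Brauer's theorem follows the
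construction of compatible systems from potential automorphy (cf.\
\cite[\S5.5]{BLGGT}). Isolating one place by a very ramified twist, as in
Lemma \ref{unram}, is a device of Deligne \cite[\S9]{De1}.

The paper is arranged as follows. In \S\ref{prelim} we state the facts that
we quote about the two kinds of coefficients, and show that every pure
semisimple $\ell$-adic sheaf is a summand of one that has a companion. In
\S\ref{groups} we prove two statements about semisimple groups. The counting
argument and the descent occupy \S\ref{construction}. The correspondence is
stated and deduced in \S\ref{langlands}.

\subsection*{Conventions and notations}
We fix primes $p\neq\ell$ and isomorphisms $\Qp\cong\mb{C}\cong\Ql$, by which
we identify the three fields. A \emph{function field} $F$ is the function
field of a smooth proper geometrically connected curve $X$ over a finite
field $k$ of characteristic $p$, and we put $q:=\#k$. The letter $U$ denotes
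a dense open subset of $X$. Finite extensions of function fields are assumed
separable. Representations of algebraic groups are algebraic and finite
dimensional, and $G^{\der}$ is the derived group of $G$.

\section{Preliminaries}
\label{prelim}

\subsection{Review of isocrystals on curves}
We state the facts for both kinds of coefficients. For $\ell$-adic sheaves
they are classical (see \cite{De2}), and the references are for isocrystals.

\subsubsection{}
\label{cat}
Let $\mc{C}_\ell(U)$ be the category of lisse Weil $\Ql$-sheaves on $U$, and
$\mc{C}_p(U)$ the category of overconvergent $F$-isocrystals on $U$ with
coefficients in $\Qp$. Both are neutral Tannakian categories over $\mb{C}$.
They do not change if $U$ is regarded as a curve over a subfield $k_0$ of
$k$; for isocrystals the reason is that Frobenius permutes the factors of
$W(k)\otimes_{W(k_0)}\Qp$ cyclically. For $\lambda\in\{\ell,p\}$ put
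$\mc{C}_\lambda(F):=2\text{-}\varinjlim_U\mc{C}_\lambda(U)$. An object $E$ is
\emph{unramified at $x$} if it is defined on some $U$ containing $x$. Its
fiber at $x$ then carries the linearized geometric Frobenius $\Fr_x$, and we
put
\[
 L_x(E,t):=\det(1-t^{\deg x}\Fr_x)^{-1},\qquad
 L_U(E,t):=\prod_{x\in|U|}L_x(E,t).
\]
An object is \emph{constant} if it comes from $\mr{Spec}(k)$. A \emph{twist}
is a tensor product with a constant object of rank one. The \emph{monodromy
group} $G(E)$ is the Tannakian group of the category generated by $E$. It is
reductive when $E$ is semisimple, and we identify its representations with
the objects of that category. We use the following facts.
\begin{enumerate}
 \item\label{open}
      The functor $\mc{C}_\lambda(U)\to\mc{C}_\lambda(F)$ is fully faithful
      and its image is stable under subobjects \cite[5.2.1, 5.3.1]{Ke3}.
      Thus $G(E)$ does not depend on $U$.
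 \item\label{resind}
      For a finite extension $F'/F$, inverse and direct image along finite
      \'etale coverings give exact functors $\Res=\Res_{F'}$ and
      $\Ind=\Ind_{F'}$. They are adjoint on both sides and satisfy the
      projection formula and Galois descent. Their effect on local
      $L$-factors is given by the same formulas for $\lambda=\ell$ and
      $\lambda=p$.
 \item\label{finite}
      The objects of $\mc{C}_\lambda(U)$ with finite monodromy group are the
      representations of $\pi_1(U)$ with finite image, compatibly with
      inverse images and with Frobenius at closed points. Indeed, such an
      isocrystal is unit-root, and the unit-root objects of $\mc{C}_p(U)$
      are the $p$-adic representations of $\pi_1(U)$ with finite local
      monodromy \cite{Cr1,T}.
 \item\label{rankone}
      Every object has a twist whose determinant has finite order
      \cite[6.1]{A1}.
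\end{enumerate}

\begin{lem}
 \label{cover}
 The functors $\Res$ and $\Ind$ preserve semisimplicity. If $E$ is
 semisimple, then $G(\Res_{F'}E)$ has finite index in $G(E)$, and it is
 connected for all $F'$ containing a suitable finite extension of $F$.
\end{lem}
\begin{proof}
 Let $F'/F$ be Galois. If $E$ is irreducible, the socle of $\Res E$
 descends, so $\Res E$ is semisimple. Conversely, if $\Res E$ is semisimple,
 so is $E$, by averaging splittings. The first assertion follows by passing
 to a Galois closure.

 For any $F'$, the subgroup $G_1:=G(\Res E)$ of $G:=G(E)$ is therefore
 reductive, and $G/G_1$ is affine. Summing over the irreducible
 representations $A$ of $G$, we find
 \[
  \dim\mc{O}(G/G_1)=\sum_A\dim A\cdot\dim A^{G_1}
  =\sum_A\dim A\cdot\dim\Hom(\Ind\mathbf{1},A)\leq[F':F].
 \]
 So $G/G_1$ is finite. Finally, $G_1=G^\circ$ as soon as $F'$ trivializes a
 faithful representation of $G/G^\circ$, and such an $F'$ exists by
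 \ref{cat}~\eqref{finite}.
\end{proof}

\subsubsection{}
\label{coh}
Let $U$ be affine and $E\in\mc{C}_\lambda(U)$. We write $H^i(U,E)$ and
$H^i_{\mr{c}}(U,E)$ for geometric \'etale cohomology or for rigid cohomology.
For $y\in X\setminus U$, let $H^0(\eta_y,E)$ be the sum, over the geometric
points above $y$, of the inertia invariants of $E$ if $\lambda=\ell$, and of
the horizontal sections of $E$ over the Robba ring if $\lambda=p$. These are
finite dimensional spaces with an automorphism $\Fr$.
\begin{enumerate}
 \item\label{trace}
      We have $L_U(E,t)=\det(1-t\Fr;H^1_{\mr{c}}(U,E))/
      \det(1-t\Fr;H^2_{\mr{c}}(U,E))$ by \cite{EL}.
 \item\label{dual}
      The space $H^0(U,E)$ is the largest constant subobject of $E$, and
      $H^i_{\mr{c}}(U,E)$ is dual to $H^{2-i}(U,E^\vee)(1)$. There is an
      $\Fr$-equivariant exact sequence
      \[
       0\to H^0(U,E)\to\bigoplus_{y\notin U}H^0(\eta_y,E)\to
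       H^1_{\mr{c}}(U,E)\to H^1(U,E).
      \]
      See \cite[\S\S8--10]{Cr3}, whose quasi-unipotence hypothesis holds by
      \cite{Ke1}.
 \item\label{extend}
      We have $\dim H^0(\eta_y,E)\leq\mr{rk}(E)\deg y$, with equality if and
      only if $E$ is unramified at $y$ \cite[5.2.1]{Ke3}.
 \item\label{weil}
      If the eigenvalues of $\Fr_x$ have absolute value $1$ for all
      $x\in|U|$, then those of $\Fr$ on $H^1_{\mr{c}}(U,E)$ have absolute
      value $\leq q^{1/2}$ \cite{Ke2}.
\end{enumerate}

\begin{thm}
 \label{family}
 Let $f\colon\mc{Z}\to U$ be smooth and projective, and $j\geq0$. There is an
 object of $\mc{C}_p(U)$ with the same local $L$-factors as $R^jf_*\Ql$. The
 eigenvalues of $\Fr_x$ on these objects have absolute value $q^{j\deg x/2}$.
\end{thm}
\begin{proof}
 The convergent $F$-isocrystal of \cite[\S3]{O} has as fibers the crystalline
 cohomology groups of degree $j$ of the fibers of $f$. It is overconvergent
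 by \cite{MT} (see also \cite{Laz}). The remaining assertions are the theorem
 of Katz and Messing \cite{KM} and the Weil conjectures.
\end{proof}

\subsection{Companions}

\begin{dfn}
 \label{comp}
 Let $\mc{P}_\lambda(F)$ be the category of semisimple objects of
 $\mc{C}_\lambda(F)$ whose Frobenius eigenvalues have absolute value $1$ at
 almost all places. For two such objects put
 $\langle A,B\rangle:=\dim\Hom(A,B)$. We call $V\in\mc{P}_\ell(F)$ and
 $\mc{E}\in\mc{P}_p(F)$ \emph{companions}, and write $V\sim\mc{E}$, if
 $L_x(V,t)=L_x(\mc{E},t)$ for almost all $x$.
\end{dfn}

The categories $\mc{P}_\lambda$ and the relation $\sim$ are preserved by
direct sums, tensor products, duals, $\Res$ and $\Ind$. More generally,
suppose that $V_i\sim\mc{E}_i$ have rank $n_i$ and that $\xi$ is a
representation of $\GL_{n_1}\times\dots\times\GL_{n_m}$. Then
$\xi(V_1,\dots,V_m)\sim\xi(\mc{E}_1,\dots,\mc{E}_m)$, because the eigenvalues
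of $\xi(g_1,\dots,g_m)$ depend only on those of the $g_i$. By
\ref{cat}~\eqref{finite} and \eqref{rankone}, every object of rank one in
either category has a companion.

\begin{lem}
 \label{orth}
 If $V\sim\mc{E}$ and $V'\sim\mc{E}'$, then
 $\langle V,V'\rangle=\langle\mc{E},\mc{E}'\rangle$.
\end{lem}
\begin{proof}
 It is enough to show that, for $E\in\mc{P}_\lambda(F)$ and $U$ small, the
 order of the pole of $L_U(E,t)$ at $t=q^{-1}$ is
 $\langle\mathbf{1},E^\vee\rangle$. By \ref{coh}~\eqref{trace} and
 \eqref{weil}, this order is the multiplicity of the eigenvalue $q$ on
 $H^2_{\mr{c}}(U,E)$. By duality it is the multiplicity of the eigenvalue $1$
 on $H^0(U,E^\vee)$. This space is a subobject of the semisimple object
 $E^\vee$, so $\Fr$ acts semisimply on it, and the claim follows.
\end{proof}

\begin{cor}
 \label{virtual}
 (i) A companion is unique up to isomorphism, and a companion of an
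 irreducible object is irreducible.

 (ii) Let $V\in\mc{P}_\ell(F)$ be irreducible. If its class in the
 Grothendieck group is a $\mb{Z}$-linear combination of objects that have
 companions, then $V$ has a companion.
\end{cor}
\begin{proof}
 The irreducible objects form an orthonormal basis of the Grothendieck group
 of $\mc{P}_\lambda(F)$. By the lemma, the difference of two companions of
 one object has norm $0$, and a companion of an irreducible object has norm
 $1$. In (ii), the same combination of the companions has norm $1$ and
 positive rank. It is therefore the class of an irreducible object, and this
 object has the local $L$-factors of $V$ at almost all places.
\end{proof}

\begin{lem}
 \label{unram}
 Let $V\sim\mc{E}$. If $V$ is unramified at $x$, with Frobenius eigenvalues
 of absolute value $1$ there, then $\mc{E}$ is unramified at $x$.
\end{lem}
\begin{proof}
 Let $r$ be the rank. Choose $U$ on which the conditions of Definition
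 \ref{comp} hold at every point, with $X\setminus U=\{x\}\sqcup S$ and
 $S\neq\emptyset$. For each large $n$ prime to $p$, the Riemann--Roch theorem
 gives a function with polar divisor $n\sum_{y\in S}y$. Let $\chi_n$ be its
 Artin--Schreier character, seen in both categories. It is unramified outside
 $S$, and $\chi_n\chi_m^{-1}$ is ramified at each $y\in S$ when $m\neq n$. By
 \ref{coh}~\eqref{extend}, the $\chi_n$ are pairwise non-isomorphic as
 differential modules at $y$, and also as representations of inertia. Only
 finitely many of the $\chi_n^{-1}$ can occur in a given such object of rank
 $r$. After tensoring $V$ and $\mc{E}$ with a suitable $\chi_n$, we may thus
 assume that
 \[
  H^0(\eta_y,V)=0,\qquad H^0(\eta_y,\mc{E})=0\qquad\text{for all }y\in S.
 \]

 Then $H^0(U,V)=0$, so $H^0(\eta_x,V)$ injects into $H^1_{\mr{c}}(U,V)$. This
 gives $r\deg x$ eigenvalues of absolute value $1$. The eigenvalues on
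 $H^2_{\mr{c}}(U,V)$ have absolute value $q$ by duality. Hence
 $L_U(V,t)=L_U(\mc{E},t)$ has at least $r\deg x$ zeros on the unit circle,
 and $H^1_{\mr{c}}(U,\mc{E})$ has at least $r\deg x$ eigenvalues of absolute
 value $1$. By duality and \ref{coh}~\eqref{weil}, the eigenvalues on
 $H^1(U,\mc{E})$ have absolute value $\geq q^{1/2}$. The exact sequence of
 \ref{coh}~\eqref{dual} now gives $\dim H^0(\eta_x,\mc{E})\geq r\deg x$, and
 we conclude by \ref{coh}~\eqref{extend}.
\end{proof}

\subsection{Geometric origin}
Let $\mc{A}_r(F)$ be the set of isomorphism classes of cuspidal automorphic
representations of $\GL_r(\mb{A}_F)$ with central character of finite order.
Hecke and Frobenius eigenvalues are normalized as in \cite{Laf} and
\cite{A2}. Their agreement at an unramified place $x$ then means that the
local $L$-factors at $x$ are equal.

\begin{thm}[L.~Lafforgue]
 \label{laf}
 (i) There is a bijection $\pi\mapsto\sigma_\pi$ from $\mc{A}_r(F)$ to the
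 set of isomorphism classes of irreducible objects of $\mc{C}_\ell(F)$ of
 rank $r$ with determinant of finite order. At each place $x$ where $\pi$ is
 unramified, $\sigma_\pi$ is unramified, $L_x(\sigma_\pi,t)=L_x(\pi,t)$, and
 the eigenvalues of $\Fr_x$ have absolute value $1$.

 (ii) Suppose that $r\geq2$ and that the central character of $\pi$ is
 trivial on an id\`ele of degree $1$. Then there are a dense open subset
 $\Omega\subset X\times X$ and a separated algebraic space of finite type
 $f\colon Y\to\Omega$ such that $R^{2r-2}f_!\Ql$ and
 $(\sigma_\pi\boxtimes\sigma_\pi^\vee)(1-r)$ are lisse on $\Omega$ and have
 an irreducible constituent in common.
\end{thm}

Part (i) is \cite[VI.9, VI.10]{Laf}; an irreducible Weil sheaf with
determinant of finite order is \'etale by \cite[1.3.14]{De2}. Part (ii) is a
weak form of \cite[VI.20--VI.27]{Laf}, where $Y$ is the coarse space of a
truncated stack of shtukas. We need nothing else about $Y$.

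\begin{prop}
 \label{origin}
 Every object of $\mc{P}_\ell(F)$ is a direct summand of an object of
 $\mc{P}_\ell(F)$ that has a companion.
\end{prop}
\begin{proof}
 We may assume that the object is irreducible of rank $r\geq2$ and, after a
 twist, that it is $\sigma=\sigma_\pi$ with $\pi$ as in Theorem
 \ref{laf}~(ii). Choose a closed point $y$ such that $X\times y$ meets
 $\Omega$. Let $F_1$ be the function field of $X\times y$, and $Y_1$ the
 fiber of $Y$ over $\mr{Spec}(F_1)$. On $X\times y$ the second factor of
 $\sigma\boxtimes\sigma^\vee$ is constant. So, for some twist $\sigma'$ of
 $\sigma$, the objects $\Res_{F_1}\sigma'$ and
 $H^*_{\mr{c}}(Y_1\otimes_{F_1}\overline{F},\Ql)$ have a common constituent.
 By adjunction, $\sigma'$ is a constituent of the induced representation
 $H^*_{\mr{c}}(Y_1\otimes_{F}\overline{F},\Ql)$.

 We now work over the perfect closure $K$ of $F$, which has the same Galois
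 group, and write $H^*_{\mr{c}}$ for geometric $\ell$-adic cohomology with
 compact support. We claim that, for any separated algebraic space $Y'$ of
 finite type over $K$, each constituent of $H^*_{\mr{c}}(Y')$ occurs in the
 cohomology of a smooth projective $K$-scheme. We argue by induction on
 $\dim Y'$. By the excision sequence, the claims for a space and for a dense
 open subspace are equivalent. So we may take $Y'$ to be an integral affine
 scheme. By \cite[4.1]{dJ}, after shrinking $Y'$ there is a finite flat
 surjection $Z_0\to Y'$ with $Z_0$ dense and open in a smooth projective
 scheme. The claim holds for $Z_0$, and the trace map makes
 $H^*_{\mr{c}}(Y')$ a summand of $H^*_{\mr{c}}(Z_0)$. This proves the claim.

 Thus $\sigma'$ occurs in $H^j(Z)$ for some $j$ and some smooth projective
 $Z$ over $K$. The relative Frobenius $Z\to Z^{(p^n)}$ induces an isomorphism
 on cohomology, and $Z^{(p^n)}$ is defined over $F$ for large $n$. Spreading
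 out, we find that $\sigma'$ is a constituent of $R^jg_*\Ql$ for a smooth
 projective $g\colon\mc{Z}\to U$. Twist this sheaf so that $\sigma$ becomes a
 constituent, and semisimplify. By Theorem \ref{family}, the result lies in
 $\mc{P}_\ell(F)$ and has a companion.
\end{proof}

\section{Semisimple groups with the same invariants}
\label{groups}
The groups in this section are defined over $\mb{C}$. For a connected
semisimple group $G$ with a maximal torus and a system of positive roots, we
write $W_G$ for the Weyl group and $\rho_G$ for half the sum of the positive
roots.

\subsection{Maximal tori}

\begin{dfn}
 Two connected semisimple groups $G$ and $H$ are \emph{matched along} a torus
 $T$, given as a maximal torus of both, if
 \begin{enumerate}
  \item some inner product on $X^*(T)\otimes\mb{R}$ is invariant under both
	$W_G$ and $W_H$;
  \item $\rho_G=\rho_H$ for suitable systems of positive roots.
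 \end{enumerate}
\end{dfn}

\begin{lem}[cf.\ {\cite[\S1]{LP}}]
 \label{torus}
 Let $G$ and $H$ be connected semisimple subgroups of
 $J=\GL_{n_1}\times\dots\times\GL_{n_m}$. Assume that $\dim\xi^G=\dim\xi^H$
 for every representation $\xi$ of $J$. Then $G$ and a $J$-conjugate of $H$
 are matched along a subtorus of $J$.
\end{lem}
\begin{proof}
 Let $D$ be the diagonal torus of $J$ and $\mf{S}$ its Weyl group. After
 conjugation, $D$ contains maximal tori $T_G$ of $G$ and $T_H$ of $H$. Put
 \[
  \phi_G:=\frac{1}{\#W_G}\Bigl|\sum_{w\in W_G}\mr{sgn}(w)e^{w\rho_G}\Bigr|^2
  =\frac{1}{\#W_G}\sum_{w,w'\in W_G}\mr{sgn}(ww')\,e^{w\rho_G-w'\rho_G}.
 \]
 This is a function on the maximal compact subgroup of $T_G$. Let $\mu_G$ be
 its product with the Haar probability measure, seen as a measure on the
 maximal compact subgroup of $D$. Weyl's integration formula says that
 $\dim\xi^G=\int\mr{Tr}(\xi)\,d\mu_G$. The characters of $J$ span the
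 $\mf{S}$-invariant regular functions on $D$. So the measures
 $\sum_{s\in\mf{S}}s\mu_G$ and $\sum_{s\in\mf{S}}s\mu_H$ have the same
 Fourier coefficients, and are equal.

 Taking the Zariski closures of their supports, we get
 $\bigcup_ssT_G=\bigcup_ssT_H$. Comparing irreducible components, we may
 conjugate $H$ so that $T_G=T_H=:T$. If $sT\neq T$, then $T$ is a null set
 for $s\mu_G$ and $s\mu_H$. Hence, if $\mf{S}_T$ is the stabilizer of $T$,
 \begin{equation}
  \label{density}\tag{$\star$}
  \sum_{s\in\mf{S}_T}s\phi_G=\sum_{s\in\mf{S}_T}s\phi_H.
 \end{equation}
 The trace form of $\mr{Lie}(J)$ is positive definite on
 $X_*(T)\otimes\mb{R}$ and invariant under the normalizer of $T$ in $J$. Its
 dual is an inner product on $X^*(T)\otimes\mb{R}$ invariant under $W_G$,
 $W_H$ and $\mf{S}_T$.

 The length of $w\rho_G-w'\rho_G$ is largest exactly when
 $w'\rho_G=-w\rho_G$, that is, when $w'=ww_0$ with $w_0$ the longest element.
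 All these terms have the sign $\mr{sgn}(w_0)$, so they do not cancel. The
 longest characters on the left of \eqref{density} are thus the $2sw\rho_G$,
 and likewise on the right. It follows that $\rho_G=sw\rho_H$ for some
 $s\in\mf{S}_T$ and $w\in W_H$. We change the positive roots of $H$ by $w$
 and conjugate $H$ by $s$.
\end{proof}

\subsection{Simply connected groups}

\begin{prop}
 \label{iso}
 Let $G$ and $H$ be matched along $T$. If $G$ is simply connected, then
 $H\cong G$.
\end{prop}
\begin{proof}
 Put $\Lambda:=X_*(T)$, with the dual inner product. Let $R,R'\subset\Lambda$
 be the systems of coroots of $G$ and $H$, with bases $\Delta$ and $\Delta'$.
 The linear form $h:=\rho_G=\rho_H$ equals $1$ on $\Delta\cup\Delta'$. By
 assumption $\Delta$ is a basis of $\Lambda$, so $h(\Lambda)\subset\mb{Z}$.
 We have to show that $R'\cong R$ and that $R'$ generates $\Lambda$.

 Let $\Sigma$ be the set of primitive vectors of $\Lambda$ whose orthogonal
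 reflection preserves $\Lambda$. It is a reduced root system. It contains
 $\Delta$ and $\Delta'$, whose elements are primitive because $h=1$ on them.
 Hence it contains $R$ and $R'$, and its root lattice is $\Lambda$. We may
 treat the irreducible components of $\Sigma$ one at a time, and so we assume
 that $\Sigma$ is irreducible, of rank $n$.

 Recall that the shortest nonzero vectors in the lattice of an irreducible
 root system are its short roots (all roots being short in the simply laced
 case). Now $\Lambda$ is the orthogonal sum of the lattices of the components
 of $R$, and a shortest vector of $\Lambda$ lies in one summand. Therefore
 \emph{$R$ contains all the short roots of $\Sigma$}. Next, $h$ is the height
 function of $R$, so $\Delta=\{v\in R\mid h(v)=1\}$. Hence
 \begin{equation}
  \label{bases}\tag{$\star\star$}
  \Delta'\subset\Delta\cup\{v\in\Sigma\setminus R\mid h(v)=1\}.
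 \end{equation}
 If the last set is empty, then $\Delta'=\Delta$ and we are done. So we may
 assume $R\neq\Sigma$, and four cases remain. In the first three we use the
 Weyl group of $\Sigma$ to put $\Delta$ in standard position.

 \emph{Type $G_2$.} The reflections in short roots permute the long roots
 transitively up to sign, so $R=A_2$. If $\Delta=\{\alpha,\beta\}$, the long
 roots are $\pm(\alpha-\beta)$, $\pm(2\alpha+\beta)$ and
 $\pm(\alpha+2\beta)$. On them $h$ takes the values $0$ and $\pm3$.

 \emph{Type $C_n$, $n\geq3$.} For the same reason $R=D_n$. Then
 $h=(n-1,\dots,1,0)$, which is even on the long roots $\pm2e_i$.

 \emph{Type $F_4$.} Take $\pm e_i\pm e_j$ as the short roots, and $\pm2e_i$
 and $(\pm1,\pm1,\pm1,\pm1)$ as the long ones. The long roots form three
 orbits under the Weyl group of $D_4$, and a reflection in a root of one
 orbit exchanges the other two. So $R$ contains at most one orbit, and we may
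 assume that $R$ is the standard $D_4$ or $C_4$. For $D_4$, the form
 $h=(3,2,1,0)$ is even on all long roots. For $C_4$, we have
 \[
  \Delta=(e_1-e_2,\ e_2-e_3,\ e_3-e_4,\ 2e_4),\qquad h=\tfrac12(7,5,3,1),
 \]
 and the last set in \eqref{bases} consists of $v=(-1,1,1,1)$. As $v$ and
 $2e_4$ form an acute angle, $\Delta'$ does not contain both. So $\Delta'$ is
 either $\Delta$ or $(e_3-e_4,\ e_2-e_3,\ e_1-e_2,\ v)$. The latter has the
 same Gram matrix as $\Delta$, so it is of type $C_4$ and is a basis of
 $\Lambda$.

 \emph{Type $B_n$, $n\geq2$.} Here $\Lambda=\mb{Z}^n$ and
 $\Sigma=\{\pm e_i,\ \pm e_i\pm e_j\}$. Given a root system of rank $n$
 contained in $\Sigma$, join $i$ to $j$ when it contains one of
 $e_i\pm e_j$. On a connected block of $m$ indices it contains, after sign
 changes, all the $e_i-e_j$. Having rank $m$ there, it is the standard $B_m$
 ($m\geq1$) or $D_m$ ($m\geq2$) on that block. This applies to $R$ and to
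 $R'$. The numbers $|h(e_i)|$ are $1,\dots,m$ on a block $B_m$, and
 $0,\dots,m-1$ on a block $D_m$. Since $R$ contains every $e_i$, it has only
 blocks of type $B$, and no $h(e_i)$ vanishes. So $R'$ also has only blocks
 of type $B$, and it generates $\Lambda$. For both systems, the number of
 blocks of size $\geq m$ is the number of $i$ with $|h(e_i)|=m$. Thus
 $R'\cong R$.
\end{proof}

\section{Construction of companions}
\label{construction}
For $r\geq1$ we consider the following two statements, each of which concerns
all function fields $F$ at once:
\begin{itemize}
 \item[$(\mr{L})_r$] every object of $\mc{P}_\ell(F)$ of rank $\leq r$ has a
		    companion;
 \item[$(\mr{P})_r$] every object of $\mc{P}_p(F)$ of rank $\leq r$ has a
		    companion.
\end{itemize}
We show in this section that $(\mr{L})_{r-1}$ and $(\mr{P})_r$ imply
$(\mr{L})_r$.

\subsection{Companions after a finite extension}
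For $E\in\mc{P}_\lambda(F)$ with $G(E)$ connected, let $d(E)$ denote the rank
of the semisimple group $G(E)^{\der}$.

\begin{lem}
 \label{matched}
 Let $V_i\sim\mc{E}_i$ have rank $n_i$, for $1\leq i\leq m$. Assume that
 $G:=G(\bigoplus V_i)$ and $H:=G(\bigoplus\mc{E}_i)$ are connected. Then, for
 suitable bases of the fibers, $G^{\der}$ and $H^{\der}$ are matched along a
 subtorus of $J=\prod\GL_{n_i}$. In particular
 $d(\bigoplus V_i)=d(\bigoplus\mc{E}_i)$.
\end{lem}
\begin{proof}
 Let $\xi$ be a representation of $J$. The dimension of its space of
 $G^{\der}$-invariants is $\sum_\chi\langle\chi,\xi(V_1,\dots,V_m)\rangle$,
 where $\chi$ runs over the objects of rank one of $\mc{P}_\ell(F)$. The same
 holds for $H^{\der}$ with $\mc{P}_p(F)$. Taking companions is a bijection
 between the objects of rank one. So the two dimensions agree by Lemma
 \ref{orth}, and Lemma \ref{torus} applies.
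\end{proof}

\begin{prop}
 \label{potential}
 Assume $(\mr{P})_r$, and let $\sigma\in\mc{P}_\ell(F)$ have rank $\leq r$.
 Then $\Res_{F'}\sigma$ has a companion for some finite Galois extension
 $F'/F$.
\end{prop}
\begin{proof}
 We are free to replace $F$ by finite extensions, since we can pass to a
 Galois closure at the end. We omit $\Res$ from the notation. By Lemma
 \ref{cover}, such a replacement does not change a monodromy group that is
 already connected.

 \step{1}{Choice of two pairs of companions}
 By Proposition \ref{origin}, $\sigma$ is a summand of an object $V_1$ that
 has a companion $\mc{E}_1$. Enlarge $F$ so that $G(V_1)$ is connected. Let
 $G_1$ be its adjoint group, and $\widetilde{G}_1\to G_1$ the simply
 connected cover.

 The group $G_1$ is the image of $G(V_1)$ in the product of the projective
 linear groups of the irreducible summands of $V_1$, and each summand is a
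 twist of an \'etale sheaf. So the homomorphism from the Weil group to $G_1$
 extends to a continuous homomorphism $\pi_1(U)\to G_1(K)$, where $K$ is a
 finite extension of $\mb{Q}_\ell$ over which $\widetilde{G}_1\to G_1$ is
 defined. The map $\widetilde{G}_1(K)\to G_1(K)$ is a local isomorphism of
 $\ell$-adic Lie groups. It therefore maps a small compact open subgroup
 isomorphically onto an open subgroup. After enlarging $F$, we obtain a
 continuous lift $\pi_1(U)\to\widetilde{G}_1(K)$. Its image is Zariski dense,
 because its image in $G_1$ is.

 A faithful representation of $\widetilde{G}_1$ now gives a semisimple sheaf
 $\widetilde{V}$ with $G(\widetilde{V})=\widetilde{G}_1$. Its irreducible
 summands have trivial determinant, so $\widetilde{V}\in\mc{P}_\ell(F)$ by
 Theorem \ref{laf}~(i). By Proposition \ref{origin} again, $\widetilde{V}$ is
 a summand of an object $V_2$ that has a companion $\mc{E}_2$. Enlarge $F$
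 once more, so that
 \[
  G:=G(V_1\oplus V_2),\qquad H:=G(\mc{E}_1\oplus\mc{E}_2)
 \]
 are connected. We shall show that $\sigma$ has a companion over this field.

 \step{2}{Two isomorphic groups}
 Let $N$ be the product of the simple factors of $G^{\der}$ that act
 trivially on $V_1$. Let $M$ be the product of the simple factors of
 $H^{\der}$ that act trivially on $\mc{E}_1$. Put
 \[
  \overline{G}:=G^{\der}/N,\qquad\overline{H}:=H^{\der}/M.
 \]
 The natural map $G^{\der}\to G_1$ induces an isogeny $\overline{G}\to G_1$.
 By construction it lifts to
 $G^{\der}\to G(\widetilde{V})=\widetilde{G}_1$, and the lift kills the
 connected group $N$. We get an isogeny $\overline{G}\to\widetilde{G}_1$,
 which must be an isomorphism. Thus $\overline{G}$ is simply connected.

 By Lemma \ref{matched}, $G^{\der}$ and $H^{\der}$ are matched along a torus
 $T\subset\GL_{n_1}\times\GL_{n_2}$, where $n_i$ is the rank of $V_i$. Let
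 $T_0$ be the identity component of the kernel of $T\to\GL_{n_1}$. Then
 $T\cap N=T_0=T\cap M$, so $T/T_0$ is a maximal torus of both $\overline{G}$
 and $\overline{H}$. The space $X^*(T)\otimes\mb{R}$ is the orthogonal sum of
 the spans of the roots of the simple factors of $G^{\der}$, and the factors
 outside $N$ contribute exactly $X^*(T/T_0)\otimes\mb{R}$. Hence
 $\rho_{\overline{G}}$ is the orthogonal projection of $\rho_{G^{\der}}$ to
 this subspace. The same holds for $H$. So $\overline{G}$ and $\overline{H}$
 are matched along $T/T_0$, and Proposition \ref{iso} gives
 $\overline{G}\cong\overline{H}$.

 \step{3}{Counting}
 Let $I(\overline{G})$ and $I(\overline{H})$ be the sets of isomorphism
 classes of irreducible representations of dimension $\leq r$. They are
 finite by Weyl's dimension formula, and they have the same cardinality by
 Step~2. We construct an injection $I(\overline{H})\to I(\overline{G})$.
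 Recall that an irreducible representation of a connected reductive group
 stays irreducible on the derived group. Conversely, an irreducible
 representation of the derived group extends to the whole group, uniquely up
 to a character.

 For each $\alpha\in I(\overline{H})$, choose a representation
 $\mc{F}_\alpha$ of $H$ that extends it. This is an irreducible object of
 $\mc{P}_p(F)$ of rank $\leq r$. By $(\mr{P})_r$ it has a companion
 $\tau_\alpha$, which is irreducible by Corollary \ref{virtual}. Now
 $\mc{F}_\alpha$ is a summand of $\xi(\mc{E}_1,\mc{E}_2)$ for some
 representation $\xi$ of $\GL_{n_1}\times\GL_{n_2}$. By Lemma \ref{orth},
 $\tau_\alpha$ is a summand of $\xi(V_1,V_2)$, so it is a representation of
 $G$. The monodromy groups below are quotients of $G$ or $H$, hence
 connected. Using Lemma \ref{matched} twice, and the fact that $M$ acts
 trivially on $\mc{F}_\alpha$, we get
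 \[
  d(V_1\oplus\tau_\alpha)=d(\mc{E}_1\oplus\mc{F}_\alpha)
  =d(\mc{E}_1)=d(V_1).
 \]
 For a representation $A$ of $G$, the number $d(A)$ is the sum of the ranks
 of the simple factors of $G^{\der}$ that act nontrivially on $A$. Therefore
 $N$ acts trivially on $\tau_\alpha$, and $\tau_\alpha$ defines an element of
 $I(\overline{G})$.

 Suppose that $\alpha$ and $\beta$ give the same element. Then
 $\tau_\alpha\cong\tau_\beta\otimes\chi$ with $\chi$ of rank one. By
 uniqueness of companions, $\mc{F}_\alpha\cong\mc{F}_\beta\otimes\chi'$,
 where $\chi\sim\chi'$. Being a summand of
 $\mc{F}_\alpha\otimes\mc{F}_\beta^\vee$, the object $\chi'$ is a character
 of $H$, and so $\alpha=\beta$.

 Our map is thus injective, and therefore bijective. An irreducible summand
 of $\sigma$ is a representation of $G$ of dimension $\leq r$ on which $N$
 acts trivially, since $\sigma\subset V_1$. It is therefore of the form
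 $\tau_\alpha\otimes\chi$ with $\chi$ of rank one, and it has a companion.
\end{proof}

\subsection{Descent}

\begin{lem}
 \label{solvable}
 Assume $(\mr{L})_{r-1}$ and $(\mr{P})_r$. Let $F'/F$ be a finite Galois
 extension with solvable group, and let $\sigma\in\mc{P}_\ell(F)$ have rank
 $r$. If $\Res_{F'}\sigma$ has a companion, then so does $\sigma$.
\end{lem}
\begin{proof}
 We may assume that the group is cyclic of prime order $m$, with generator
 $g$. By $(\mr{L})_{r-1}$ we may assume that $\sigma$ is irreducible. If
 $\Res\sigma$ is reducible, then $\sigma\cong\Ind\tau$ with $\tau$ of rank
 $r/m$, by Clifford theory. In this case we apply $(\mr{L})_{r-1}$ to $\tau$
 and induce.

 Suppose that $\Res\sigma$ is irreducible, with companion $\mc{F}'$. By
 Corollary \ref{virtual}, $\mc{F}'$ is irreducible and there is an
 isomorphism $u\colon g^*\mc{F}'\to\mc{F}'$. The $m$-fold iterate of $u$ is a
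 scalar, and we rescale $u$ to make it $1$. Then $\mc{F}'$ descends to an
 object $\mc{F}\in\mc{P}_p(F)$ of rank $r$. By $(\mr{P})_r$ this object has a
 companion $\sigma_1$. Now $\Res\sigma_1\cong\Res\sigma$ is irreducible, so
 $\sigma\cong\sigma_1\otimes\chi$ for a character $\chi$ of
 $\mr{Gal}(F'/F)$. Hence $\sigma\sim\mc{F}\otimes\chi$.
\end{proof}

\begin{thm}
 \label{induction}
 For $r\geq2$, the statements $(\mr{L})_{r-1}$ and $(\mr{P})_r$ imply
 $(\mr{L})_r$.
\end{thm}
\begin{proof}
 Let $\sigma\in\mc{P}_\ell(F)$ be irreducible of rank $r$. Take $F'/F$ as in
 Proposition \ref{potential}, with Galois group $\Gamma$. By Brauer's
 theorem, the trivial character of $\Gamma$ equals
 $\sum_ia_i\Ind_{\Gamma_i}^\Gamma\chi_i$, with integers $a_i$, nilpotent
 subgroups $\Gamma_i$, and characters $\chi_i$ of degree one. Let $F_i$ be
 the fixed field of $\Gamma_i$. The projection formula gives
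 \[
  [\sigma]=\sum_ia_i\,
  \bigl[\Ind_{F_i}\bigl((\Res_{F_i}\sigma)\otimes\chi_i\bigr)\bigr].
 \]
 Each $\Res_{F_i}\sigma$ has a companion, by Lemma \ref{solvable} applied to
 $F'/F_i$. Hence so does each object on the right, and we conclude by
 Corollary \ref{virtual}~(ii).
\end{proof}

\section{Langlands correspondence}
\label{langlands}

\subsection{Statement of the theorem}
Let $\mc{I}_r(F)$ be the set of isomorphism classes of irreducible objects of
$\mc{C}_p(F)$ of rank $r$ with determinant of finite order. No purity is
assumed. The local factors of isocrystals at arbitrary places are those of
\cite{A1}.

\begin{thm}[Langlands correspondence for isocrystals]
 \label{main}
 Let $F$ be a function field and $r,r'\geq1$.
 \begin{enumerate}
  \item\label{bij}
       There are mutually inverse maps
       \[
        \mc{E}_\bullet\colon\mc{A}_r(F)\rightleftarrows\mc{I}_r(F)
        \colon\pi_\bullet
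       \]
       such that corresponding objects have the same unramified places, and
       their Hecke and Frobenius eigenvalues agree at each of these places.
  \item\label{factors}
       Suppose that $\pi\in\mc{A}_r(F)$ corresponds to $\mc{E}$ and that
       $\pi'\in\mc{A}_{r'}(F)$ corresponds to $\mc{E}'$. Let $\psi$ be a
       nontrivial character of $\mb{A}_F/F$. Then, for every $x\in|X|$,
       \[
        L_x(\pi\times\pi',t)=L_x(\mc{E}\otimes\mc{E}',t),\qquad
        \varepsilon_x(\pi\times\pi',t,\psi_x)
        =\varepsilon_x(\mc{E}\otimes\mc{E}',t,\psi_x).
       \]
 \end{enumerate}
\end{thm}

In rank one, the theorem is class field theory combined with
\ref{cat}~\eqref{finite}; see \cite[\S6]{A1}. The last result that we quote
is the $p$-adic form of Deligne's recurrence principle, which rests on the
product formula \cite{AM} and on the converse theorem of Piatetski-Shapiro.

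\begin{thm}[{\cite[\S5]{A1}}]
 \label{rec}
 Let $r\geq2$, and assume Theorem \ref{main} for $F$ in all ranks $<r$.

 (i) For each $\mc{E}\in\mc{I}_r(F)$ there is $\pi_{\mc{E}}\in\mc{A}_r(F)$
 with the following property: at every place $x$ where $\mc{E}$ is
 unramified, $\pi_{\mc{E}}$ is unramified and
 $L_x(\pi_{\mc{E}},t)=L_x(\mc{E},t)$.

 (ii) If part \eqref{bij} of Theorem \ref{main} also holds in rank $r$, then
 part \eqref{factors} holds for all pairs of ranks $\leq r$.
\end{thm}

\subsection{Proof of the theorem}

\subsubsection{}
We argue by induction on the rank, for all function fields at once. Let
$r\geq2$, and assume the theorem in ranks $<r$. By
\ref{cat}~\eqref{rankone}, it is enough to check the statements $(\mr{L})$
and $(\mr{P})$ on irreducible objects with determinant of finite order. By
Theorem \ref{laf}~(i), such an $\ell$-adic object is some $\sigma_\pi$, and
if its rank is $<r$ then $\mc{E}_\pi$ is a companion. So $(\mr{L})_{r-1}$
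holds.

Let $\mc{E}\in\mc{I}_{r'}(F)$ with $r'\leq r$. The representation
$\pi_{\mc{E}}$ exists by the induction hypothesis or by Theorem
\ref{rec}~(i). Then $\mc{E}$ and $\sigma_{\pi_{\mc{E}}}$ have the same local
$L$-factors at almost all places. Thus $\mc{E}$ lies in $\mc{P}_p(F)$ and
$\sigma_{\pi_{\mc{E}}}\sim\mc{E}$. So $(\mr{P})_r$ holds, and Theorem
\ref{induction} gives $(\mr{L})_r$.

\subsubsection{Conclusion of the proof}
The map $\pi_\bullet\colon\mc{I}_r(F)\to\mc{A}_r(F)$ is injective, because
$\mc{E}$ is the unique companion of $\sigma_{\pi_{\mc{E}}}$. Let
$\pi\in\mc{A}_r(F)$. By $(\mr{L})_r$, the sheaf $\sigma_\pi$ has a companion
$\mc{E}$, which is irreducible of rank $r$. Some positive power of
$\det\mc{E}$ is a companion of the trivial sheaf, and is therefore trivial.
So $\mc{E}\in\mc{I}_r(F)$, and $\pi_{\mc{E}}=\pi$ by strong multiplicity one.
Thus $\pi_\bullet$ is bijective, and we let $\mc{E}_\bullet$ be its inverse.

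If $\pi$ is unramified at $x$, then so is $\mc{E}_\pi$, by Theorem
\ref{laf}~(i) and Lemma \ref{unram}. If $\mc{E}_\pi$ is unramified at $x$,
then $\pi$ is unramified at $x$ and the eigenvalues agree, by Theorem
\ref{rec}~(i). This proves \eqref{bij} in rank $r$. Part \eqref{factors} in
ranks $\leq r$ follows by Theorem \ref{rec}~(ii), and the induction is
complete.
\qed

\subsection{An application}
We end with the case of curves of \cite[1.2.10 (vi)]{De2}.

\begin{cor}
 Let $\sigma$ be an irreducible lisse $\Ql$-sheaf with determinant of finite
 order on a smooth connected curve $U$ over a finite field of characteristic
 $p$. There is an irreducible overconvergent $F$-isocrystal on $U$, unique up
 to isomorphism, with the same Frobenius eigenvalues as $\sigma$ at every
 closed point of $U$.
\end{cor}
\begin{proof}
 Write $\sigma=\sigma_\pi$. By \cite[VI.9]{Laf}, $\pi$ is unramified on $U$,
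 so $\mc{E}_\pi$ has the required property. Uniqueness follows from Corollary
 \ref{virtual} and \ref{cat}~\eqref{open}.
\end{proof}

\end{document}
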